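\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\sv}{\mathsf v}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stable collapse in the Hartree equation]{Stable collapsing shell solutions to\\ the focusing inter-critical Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study blow-up in the focusing Hartree equation with the Newtonian potential in its inter-critical dimension,
$$iu_t+\Delta u+(|x|^{-3}*|u|^2)u=0,\quad x\in\R^5 .$$
We prove that there is an open set of radial $H^1$ data for which almost all of the mass falls into the origin along a thin shell of radius $\sim(T-t)^{2/5}$ and forms a Dirac mass. The gradient grows like $(T-t)^{-3/5}$, whereas the self-similar rate is $(T-t)^{-1/4}$. Thus, stable radial blow-up in the $L^2$-supercritical generalized Hartree equation need not be self-similar, contrary to a conjecture of Yang, Roudenko and Zhao. The radial stability of collapsing rings for the nonlinear Schr\"odinger equation is an open problem of Merle, Rapha\"el and Szeftel; we obtain its analog for the nonlocal equation. The proof uses a monotonicity formula and a microlocal study of the waves that overtake the shell, and needs no spectral information.
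\end{abstract}

\maketitle

\section{Introduction}

Consider the focusing generalized Hartree equation
\begin{equation}\label{gH}
iu_t+\Delta u+\left(|x|^{-(N-\gamma)}*|u|^p\right)|u|^{p-2}u=0,\quad x\in\R^N,\ 0<\gamma<N,\ p\ge2 .
\end{equation}
Its solutions conserve the mass $M[u]=\|u\|_{L^2}^2$ and the energy
$$E[u]=\frac12\int|\nabla u|^2-\frac1{2p}\int\left(|x|^{-(N-\gamma)}*|u|^p\right)|u|^p ,$$
and the critical index is $s_c=\frac N2-\frac{\gamma+2}{2(p-1)}$. The classical case $p=\gamma=2$, known as the Schr\"odinger--Newton equation, is inter-critical ($0<s_c<1$) only for $N=5$. It then reads
\begin{equation}\label{H}
iu_t+\Delta u+\left(|x|^{-3}*|u|^2\right)u=0,\quad x\in\R^5,
\end{equation}
with $s_c=\frac12$ and the scaling $u\mapsto\lambda^2u(\lambda^2t,\lambda x)$.

Arora \& Roudenko \cite{AR} obtained the scattering versus blow-up dichotomy for \eqref{gH} under the mass-energy threshold. Their blow-up argument is based on the virial identity and does not describe the singularity. They asked how the nonlocal potential affects the blow-up dynamics, and whether it leads to behavior that differs from that of the nonlinear Schr\"odinger equation (NLS). Yang, Roudenko \& Zhao \cite{YRZ} studied this question for radial solutions with $\gamma=2$. Based on simulations in dimensions $3$ and $4$, they conjectured \cite[Conjecture 2]{YRZ} that a stable blow-up in the $L^2$-supercritical case is self-similar, with
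\begin{equation}\label{ss}
\|\nabla u(t)\|_{L^2}\sim(T-t)^{-\frac{1-s_c}2}.
\end{equation}
Explicit blow-up dynamics for the Hartree equation have been constructed in the mass-critical case, see Krieger, Lenzmann \& Rapha\"el \cite{KLR} and Schmid \& Wu \cite{SW}.

More is known for the $L^2$-supercritical NLS. Self-similar blow-up is stable when $s_c$ is small \cite{MRS1}, and it exists for the 3d cubic equation \cite{DS}. For the quintic equation, Rapha\"el \cite{R} and Rapha\"el \& Szeftel \cite{RS} proved radial stability of blow-up on a fixed sphere; there the dynamics reduces to the mass-critical problem in one dimension. A different possibility is a \emph{strong collapse} \cite{ZK}, in which a positive mass falls into a point. Radial solutions doing this along a collapsing ring were predicted by Fibich, Gavish \& Wang \cite{FGW} and Holmer \& Roudenko \cite{HR}. They were constructed by Holmer, Perelman \& Roudenko \cite{HPR} and Merle, Rapha\"el \& Szeftel \cite{MRS2}, who solve the equation backward from the singular time and so obtain special solutions. Numerically the rings are stable under radial perturbations, and proving this is stated as an open problem in \cite{MRS2}. To the best of our knowledge, no collapsing ring has been proved stable, for a local or a nonlocal nonlinearity.

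We now state the main result of this paper.

\begin{theorem}[Stable collapse]\label{main}
For every $\varepsilon\in(0,1)$ there is a nonempty open set $\mathcal O\subset H^1_{rad}(\R^5)$, invariant under scaling and consisting of data of negative energy, with the following property. Let $u_0\in\mathcal O$ and $M=M[u_0]$. Then the solution $u(t)$ of \eqref{H} blows up at a finite time $T$, and with
$$\lambda(t)=\left(\tfrac{25}2M\right)^{1/5}(T-t)^{2/5}$$
the following hold.
\begin{enumerate}
\item (Blow-up rate) For all $0\le t<T$,
$$(1-\varepsilon)\frac{\sqrt M\,\lambda(t)}{5(T-t)}\le\|\nabla u(t)\|_{L^2}\le(1+\varepsilon)\frac{\sqrt M\,\lambda(t)}{5(T-t)} .$$
In particular, $\|\nabla u(t)\|_{L^2}\sim(T-t)^{-3/5}$.
\item (Concentration on a shell) For all $0\le t<T$,
$$\int_{||x|-\lambda(t)|\le\varepsilon\lambda(t)}|u(t,x)|^2\,dx\ge(1-\varepsilon)M .$$
\item (Point mass) There are $u^*\in L^2$ and $m^*\ge(1-\varepsilon)M$ such that $|u(t)|^2\rightharpoonup m^*\delta_0+|u^*|^2$ as $t\to T$.
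\end{enumerate}
\end{theorem}

\begin{remark}
For \eqref{H} the rate \eqref{ss} is $(T-t)^{-1/4}$. Hence, the conjecture of \cite{YRZ}, as a statement about all stable radial blow-up, is false for $N=5$, $p=2$. A stable self-similar regime may still exist next to ours. The set $\mathcal O$ contains $C_c^\infty$ functions of every mass. We make no claim about nonradial perturbations or other values of $N,\gamma,p$.
\end{remark}

The function $\lambda$ solves $\ddot\lambda=-3M\lambda^{-4}$, the equation of a classical shell falling in its own field. If $R(t)$ is the radius of the shell, then $h=R^{1/2}$ acts as a Planck constant, and the speed of the shell is of order $h^{-3}$. A monotonicity formula keeps the shell together. It localizes the Sundman--McGehee inequality for total collisions \cite{McG} by means of a modulated energy as in Brenier \cite{B}.

The main difficulty is inside the shell. A wave of frequency $h^{-3}$ that overtakes the shell focuses at the origin. If its $L^2$ norm exceeds $h^{3/2}$, then it is large in $\dot H^{1/2}$ and could blow up first, while the energy bounds only show that its norm is less than a small constant. Moreover, for an open set of data there is no rate at which the solution settles down, and the potential may be rough on the scale of the wavelength.

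We resolve this in two steps. First, outside an explicit set $\A$ of slow classical trajectories the solution has size $h^{1-}$, by a bilinear estimate. Second, the rough part of the nonlinearity produces from velocities $w_1,w_2,w_3$ in $\A$ only the velocity $w_1-w_2+w_3$. Relative to the shell, and in suitable units, velocities in $\A$ near the shell are below $0.18$, while a wave needs the velocity $0.6$ to reach the origin first. Since $3\cdot0.18<0.6$, such waves have size $h^{5/3-}$, which is enough.

The paper is organized as follows. In Section \ref{pre} we collect the tools and set up the bootstrap. Section \ref{shell} treats the motion of the shell, and Section \ref{high} the high frequencies. In Section \ref{micro} we localize the solution in phase space. In Section \ref{inner} we control the interior of the shell, and in Section \ref{end} we conclude.

\section{Preliminaries}\label{pre}

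\subsection{Normalization and Newton's theorem}
Replacing $u(t,x)$ by $\frac5{\sqrt8}u(t/2,x)$ and using the scaling, we consider from now on radial solutions of
\begin{equation}\label{eq}
iu_t+\tfrac12\Delta u=\Phi u,\qquad \Phi=-\tfrac4{25}|x|^{-3}*|u|^2,\qquad\|u\|_{L^2}=1 .
\end{equation}
In this normalization $\lambda(t)=(T-t)^{2/5}$. The energy is $\frac12\int(|\nabla u|^2+\Phi|u|^2)$. The problem is locally well-posed in $H^1$, solutions belong to $L^2_{t,loc}W^{1,10/3}_x$, and $\|\nabla u\|_{L^2}\to\infty$ at a finite maximal time \cite{GV,C,AR}. Let $m(t,r)=\int_{|x|\le r}|u|^2$. By Newton's theorem, $\Phi(r)=-\frac4{25}\int\max(r,|x'|)^{-3}|u(x')|^2dx'$, and hence
\begin{equation}\label{newton}
\partial_r\Phi=\frac{12}{25}\,\frac m{r^4},\qquad\frac12\int\Phi|u|^2=-\frac6{25}\int_0^\infty\frac{m^2}{r^4}\,dr .
\end{equation}

Given $t_1$ and $h>0$, put $r=h^2y$, $t=t_1+h^5\sigma$ and
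\begin{equation}\label{f}
f(\sigma,y)=|\mathbb S^4|^{1/2}\,h\,r^2u(t,r),\qquad y>0 .
\end{equation}
With $D=-i\partial_y$ we have $\|f\|_{L^2}=1$, $\|hDf\|_{L^2}\le h^3\|\nabla u\|_{L^2}$, $\partial_ym=|f|^2$, and
\begin{equation}\label{feq}
ih\partial_\sigma f=\tfrac12(hD)^2f+Uf,\qquad U=h^6\Phi+\frac{h^2}{y^2},\qquad\partial_yU=\frac{12}{25}\,\frac m{y^4}-\frac{2h^2}{y^3}.
\end{equation}

\subsection{Linear estimates}
Fix $s=\frac{11}{20}$ and $q=\frac{100}{19}$. The endpoint Strichartz estimate \cite{KT} and the Sobolev embedding give
\begin{equation}\label{stri}
\|g\|_{L^\infty_t\dot H^s\cap L^2_tL^q}\lesssim\|g(0)\|_{\dot H^s}+\|(i\partial_t+\tfrac12\Delta)g\|_{L^1_t\dot H^s}.
\end{equation}
We use Hardy's inequality $\||x|^{-a}g\|_{L^2}\lesssim\|g\|_{\dot H^a}$, $0\le a\le1$. By interpolation it implies
\begin{equation}\label{mult}
\|Vg\|_{\dot H^s}\lesssim\left(\|V\|_{L^\infty}+\||x|\nabla V\|_{L^\infty}\right)\|g\|_{\dot H^s}.
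\end{equation}
We write $P_{\le\Lambda}$ for a smooth radial Fourier multiplier equal to $1$ for frequencies up to $\Lambda$ and to $0$ beyond $2\Lambda$, and $P_{>\Lambda}=1-P_{\le\Lambda}$.

The next lemma is the one-dimensional interaction Morawetz estimate of Planchon \& Vega \cite{PV} and Colliander, Grillakis \& Tzirakis \cite{CGT}, with a bounded force added.

\begin{lemma}[Bilinear estimate]\label{bil}
Let $0<h\le1$, and let $f_1,f_2\in C(J;H^1(\R))$ solve
$$ih\partial_\sigma f_k=\tfrac12(hD)^2f_k+U_kf_k+hF_k$$
with real $U_k$, where $|J|+|\partial_yU_k|\lesssim1$. Let $\mathcal N_k=\sup_J(\|f_k\|_{L^2}+\|hDf_k\|_{L^2})+\|F_k\|_{L^1L^2}$. Then
$$\|hD(f_1\bar f_2)\|_{L^2L^2}\lesssim\mathcal N_1\mathcal N_2,\qquad\|f_1\|_{L^6L^\infty}\lesssim h^{-1/3}\mathcal N_1 .$$
\end{lemma}

\begin{proof}
By mollification we may assume that $f_k$ is smooth in $y$. Let $\rho_k=|f_k|^2$, $j_k=\operatorname{Re}(\bar f_k\,hDf_k)$ and $n_k=\operatorname{sgn}*\rho_k$. If $F_k=0$, then
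$$\partial_\sigma\rho_k+\partial_yj_k=0,\qquad\partial_\sigma j_k+\partial_y\left(|hDf_k|^2-\tfrac{h^2}4\partial_y^2\rho_k\right)=-\rho_k\partial_yU_k ,$$
and therefore
$$\frac d{d\sigma}\int(j_1n_2+j_2n_1)=2\int|hD(f_1\bar f_2)|^2-\int(\rho_1n_2\,\partial_yU_1+\rho_2n_1\,\partial_yU_2).$$
The source $F_1$ adds terms bounded by $C\|F_1\|_{L^2}\mathcal N_1\mathcal N_2^2$; here we integrate by parts to remove the derivative from $F_1$, and use $h\|\rho_2\|_{L^\infty}\lesssim\mathcal N_2^2$. The source $F_2$ is treated in the same way. Integration over $J$ gives the first bound. The second follows from the first and $\|\rho_1\|_{L^\infty}^3\lesssim\|\rho_1\|_{L^1}\|\partial_y\rho_1\|_{L^2}^2$.
\end{proof}

\begin{lemma}[Finite speed in phase space]\label{speed}
Let $J$ be an interval containing $0$. Let $W\in L^1(J;L^\infty(\R^n))$ be real, with spatial frequencies at most $L$, and put $I=\int_J\|\nabla W\|_{L^\infty}dt$. Let $\mathcal U(t)$ be the propagator of $ig_t+\frac12\Delta g=Wg$ from time $0$, and $e$ a unit vector. Let either $X(t)=e\cdot D$ and $b=1$, or $X(t)=e\cdot(x-tD)$ and $b=|J|$. Then for $\ell\in\R$, $d>0$ and $t\in J$,
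$$\left\|1_{X(t)\ge\ell+d}\ \mathcal U(t)\ 1_{X(0)\le\ell}\right\|_{L^2\to L^2}\le\exp\left(\frac{CbI-d}{bL}\right),$$
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The operator $X(t)$ commutes with $i\partial_t+\frac12\Delta$. Conjugation by $e^{X(t)/(bL)}$ replaces $W(x)$ by $W(x+i\zeta e)$, up to a unitary factor, where $|\zeta|\le1/L$. By Taylor's formula and Bernstein's inequality, $|\Im W(x+i\zeta e)|\le CL^{-1}\|\nabla W\|_{L^\infty}$. Hence $\|e^{X(t)/(bL)}g(t)\|_{L^2}\le e^{CI/L}\|e^{X(0)/(bL)}g(0)\|_{L^2}$, which gives the claim.
\end{proof}

\subsection{Initial data and the bootstrap}
Fix a real $\varphi\in C_c^\infty(\R)$ with $\|\varphi\|_{L^2}=1$. For small $h_0>0$ let $T_0=h_0^5$ and
$$u_\star(x)=\frac{h_0^{-5/4}}{|\mathbb S^4|^{1/2}|x|^2}\ \varphi\Big(\frac{|x|-h_0^2}{h_0^{5/2}}\Big)\exp\Big(-\tfrac25i\,(1-h_0^{1/4})\,h_0^{-3}|x|\Big).$$
We call a radial $u_0$ \emph{admissible} if $\|u_0\|_{L^2}=1$ and $\|u_0-u_\star\|_{H^1}<h_0^{10}$. By \eqref{newton}, its energy is $\frac2{25}h_0^{-6}\big((1-h_0^{1/4})^2-1+O(h_0^{1/2})\big)<0$. Each integration by parts in $\hat u_\star(\eta)$ gains a factor $|\eta|^{-1/6}$ when $|\eta|\ge h_0^{-3}$, so
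\begin{equation}\label{data}
\|1_{|D|\ge\Lambda}u_0\|_{L^2}\lesssim\Lambda^{-1}\quad\text{for }\Lambda\ge h_0^{-3}.
\end{equation}

Let $\psi_0(y)=\frac{y^2-1}{y^2+1}$. Define the radius $R(t)$, a $C^1$ function, by
\begin{equation}\label{R}
\int\psi_0\big(|x|/R(t)\big)|u(t,x)|^2dx=0,\qquad\text{and put}\quad h(t)=R(t)^{1/2}.
\end{equation}
Let $c_0=\frac1{250}$ and $c_1=\frac{c_0}{10}$. Let $\chi_1$ be a smooth cutoff function of $|x|/R(t)$, equal to $1$ on $[0,c_1]$ and supported in $[0,2c_1]$. For a small absolute constant $\eta$, we assume that on $[0,t^*]$
\begin{gather}
\int\min\Big(\Big|\frac{|x|}{R}-1\Big|,1\Big)|u|^2dx\le\eta,\qquad|t+R^{5/2}-T_0|\le\eta T_0,\label{B1}\\
\|\chi_1u\|_{L^\infty([0,t^*];\dot H^s)}+\|\chi_1u\|_{L^2([0,t^*];L^q)}\le1 .\label{B2}
\end{gather}
These hold with strict inequalities for small $t^*$. In Sections \ref{shell}--\ref{inner} we improve them.

Throughout, $h_0$ is sufficiently small. Implicit constants do not depend on $h_0$, the admissible data, or $t\le t^*$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $h_0\to0$, uniformly in the data, $t$ and $t^*$.

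\section{Motion of the shell}\label{shell}

Let $y_*=2^{1/5}$. There is a smooth function $\sv(y)=-\frac25y+\omega(y)$ on $[0,\infty)$, equal to a multiple of $y^{-3/2}$ for large $y$, such that $G=-\frac35\sv-\omega\sv'$ satisfies
\begin{equation}\label{G}
\omega=0\ \text{ on }[0,y_*],\qquad\omega,\omega'\ge0,\qquad\tfrac{12}{25}\le y^4G\le\tfrac{12}{25}+\eta\ \text{ on }[y_*,\infty).
\end{equation}
Indeed, take $\sv=\max(-\frac25y,-\frac25\sqrt{2m_1}\,y^{-3/2})$ with $m_1>1$ close to $1$. Then $G=\frac6{25}y$ to the left of the corner and $G=\frac{12}{25}m_1y^{-4}$ to the right. Since $\omega=0$ at the corner, smoothing it on a short interval changes $G$ arbitrarily little.

For \emph{any} $T>t$, let $\vartheta=T-t$, $y=|x|/\vartheta^{2/5}$, $V=\vartheta^{-3/5}\sv(y)\frac x{|x|}$ and $\nabla_Vu=\nabla u-iVu$. Define
$$\mathcal L_T(t)=\frac{\vartheta^{6/5}}2\int\left(|\nabla_Vu|^2+\Phi|u|^2\right)+\int\Psi(y)|u|^2,\qquad\Psi(y)=-\int_0^yG .$$

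\begin{lemma}[Monotonicity]\label{mono}
For $0\le t<T$ we have $\mathcal L_T(t)\le\mathcal L_T(0)+CT^{2/5}$.
\end{lemma}

\begin{proof}
Let $j=\Im(\bar u\,\nabla_Vu)\cdot\frac x{|x|}$. The conservation of energy and the local conservation laws for mass and momentum give, for radial $u$,
\begin{multline*}
\frac12\frac d{dt}\int\left(|\nabla_Vu|^2+\Phi|u|^2\right)=-\frac1\vartheta\int\sv'|\nabla_Vu|^2+\vartheta^{-8/5}\int Gj\\
+\int\left(V\cdot\nabla\Phi+\tfrac14\Delta\operatorname{div}V\right)|u|^2 .
\end{multline*}
Here we used $V_t+V\cdot\nabla V=-\vartheta^{-8/5}G\frac x{|x|}$. Also,
$$\vartheta\frac d{dt}\int\Psi|u|^2=-\vartheta^{3/5}\int Gj-\int G\omega|u|^2 .$$
Using \eqref{newton} and $\int x\cdot\nabla\Phi\,|u|^2=-\frac32\int\Phi|u|^2$, we obtain
$$\vartheta\frac{d\mathcal L_T}{dt}=-\vartheta^{6/5}\int\left(\tfrac15+\omega'\right)|\nabla_Vu|^2+\int\omega\left(\tfrac{12}{25}my^{-4}-G\right)|u|^2+O(\vartheta^{2/5}).$$
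Both integrals contribute nonpositive terms, by \eqref{G} and $m\le1$.
\end{proof}

\begin{proposition}\label{motion}
On $[0,t^*]$ we have
$$\int\min\Big(\Big|\frac{|x|}{R}-1\Big|,1\Big)|u|^2=o(1),\qquad h^3\|\nabla u\|_{L^2}=\tfrac25+o(1),\qquad\frac d{dt}h^5=-1+o(1).$$
\end{proposition}

\begin{proof}
Fix $t\le t^*$, and choose $T$ so that $m(t,\vartheta^{2/5})=\frac12$. By \eqref{B1}, $\vartheta^{2/5}=(1+O(\eta))R(t)$ and $T=(1+O(\eta))T_0$. The initial shell is located at $y_0=(T_0/T)^{2/5}<y_*$, so
$$\mathcal L_T(0)=\tfrac2{25}(y_0-y_0^{-3/2})^2-\tfrac2{25}y_0^{-3}-\tfrac3{25}y_0^2+o(1)=-\tfrac1{25}(4y_0^{-1/2}+y_0^2)+o(1).$$
By Lemma \ref{mono} and the arithmetic-geometric mean inequality, $\mathcal L_T(t)\le-\frac15+o(1)$.

On the other hand, regarding $m$ as a function of $y$ and using \eqref{newton},
\begin{multline*}
\mathcal L_T(t)+\tfrac15=\frac{\vartheta^{6/5}}2\|\nabla_Vu\|_{L^2}^2+\frac6{25}\int_0^1m\,(y^5-m)\frac{dy}{y^4}\\
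+\int_1^\infty(1-m)\left(\tfrac6{25}(1+m)-y^4G\right)\frac{dy}{y^4}.
\end{multline*}
We estimate the two integrals region by region.
\begin{itemize}
\item On $[0.95,1]$ we have $m\le\frac12$, and on $[1,1.05]$ we have $m\ge\frac12$ and $G=\frac6{25}y$. These intervals contribute at least $c\,\mathcal D$, where $c>0$ is absolute and $\mathcal D=\int_{0.95}^1m+\int_1^{1.05}(1-m)$.
\item On $[c_1/2,0.95]$ we have $m=O(\eta)$, so the integrand is nonnegative.
\item On $[1.05,\infty)$ we have $1-m=O(\eta)$. By \eqref{G}, the contribution is at least $-C\eta(1-m(1.05))\ge-C\eta\mathcal D$.
\item On $[0,c_1/2]$, Hardy's inequality and \eqref{B2} give $m\lesssim r^{2s}$ and $m\lesssim r^2\|\nabla u\|_{L^2}^2$. The contribution is at least $-CR^{2s-1}\vartheta^{6/5}\|\nabla u\|_{L^2}^2$, that is, at least $-o(1)(1+\vartheta^{6/5}\|\nabla_Vu\|_{L^2}^2)$.
\end{itemize}
Since $m$ is monotone, $\int\min(|y-1|,1)|u|^2\lesssim\mathcal D$. For small $\eta$ we conclude that
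$$\vartheta^{6/5}\|\nabla_Vu\|_{L^2}^2+\int\min(|y-1|,1)|u|^2=o(1).$$
By \eqref{R}, $R=(1+o(1))\vartheta^{2/5}$, and the first two claims follow. Differentiating \eqref{R}, we get
$$\dot R=\frac{\int\psi_0'(|x|/R)\,\Im(\bar u\,\partial_ru)}{\int\frac{|x|}R\,\psi_0'(|x|/R)\,|u|^2}=-\left(\tfrac25+o(1)\right)R^{-3/2},$$
which is the third claim.
\end{proof}

Proposition \ref{motion} improves \eqref{B1}. It also shows that $h$ decreases, and that for fixed $a>0$
\begin{equation}\label{int}
\int_0^th^{-5+a}dt'\lesssim h_0^a,\qquad\int_0^th^{-5-a}dt'\lesssim h(t)^{-a}.
\end{equation}
We split $[0,t^*]$ into \emph{dyadic intervals}, on each of which $h^3$ decreases by a factor $2$ (the last one may be shorter). Their length is $O(h^5)$.

On a dyadic interval, apply Lemma \ref{bil} to $\theta f$, where $f$ is given by \eqref{f} and $\theta(y)$ is a smooth function, vanishing near $0$, with bounded derivatives. The force in \eqref{feq} is bounded on the support of $\theta$. The source $h^{-1}[\frac12(hD)^2,\theta]f$ is bounded in $L^2$ by Proposition \ref{motion}. Thus $\|\theta f\|_{L^2L^\infty}\lesssim h^{-1/3}$. Returning to $u$ and summing,
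\begin{equation}\label{Linf}
\int_0^t\|(1-\chi_1)u\|_{L^\infty}^2dt'\lesssim h(t)^{-17/3}.
\end{equation}

\section{High frequencies}\label{high}

\begin{proposition}\label{hf}
There is a constant $K_1$ such that
\begin{equation}\label{hf1}
\|1_{|D|\ge\Lambda}u(t)\|_{L^2}\lesssim\Lambda^{-1}\quad\text{for }\Lambda\ge K_1h(t)^{-3}.
\end{equation}
Moreover, with $P(t)=P_{\le100K_1h(t)^{-3}}$,
\begin{equation}\label{hf2}
\|(1-P)u\|_{L^\infty([0,t^*];\dot H^s)\cap L^2([0,t^*];L^q)}\lesssim h_0^{1/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $a(\Lambda)=\sup_{t'\le t}\|1_{|D|\ge\Lambda}u(t')\|_{L^2}$. Let $\Lambda\ge K_0h(t)^{-3}$ with $K_0$ large, and $L=\Lambda^{0.97}$. Split $\Phi=\Phi_{lo}+\Phi_{hi}$, where $\Phi_{lo}=P_{\le L}\Phi$.

\emph{Step 1. The smooth part.} Let $\Phi_1$ and $\Phi_2$ be the potentials generated by $\chi_1^2|u|^2$ and $(1-\chi_1^2)|u|^2$. By H\"older's inequality and Newton's theorem,
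\begin{equation}\label{pot}
\|\Phi_1\|_{L^\infty}\lesssim h^{1/5}\|\chi_1u\|_{L^q}^2,\qquad\|\Phi_2\|_{L^\infty}\lesssim h^{-6},\qquad\|\nabla\Phi_2\|_{L^\infty}\lesssim h^{-8}.
\end{equation}
Hence, by \eqref{B2} and \eqref{int}, $\int_0^t\|\nabla\Phi_{lo}\|_{L^\infty}\lesssim L+h(t)^{-3}$, which is a small multiple of $\Lambda$. Cover $\{|\eta|\ge\Lambda\}$ by finitely many half-spaces $\{e\cdot\eta\ge\frac34\Lambda\}$. By Lemma \ref{speed}, the propagator with potential $\Phi_{lo}$ satisfies
$$\|1_{|D|\ge\Lambda}\,\mathcal U\,1_{|D|\le\Lambda/2}\|\lesssim e^{-c\Lambda/L}$$
between any two times in $[0,t]$.

\emph{Step 2. The rough part.} We have $\Phi_{hi}=k_L*|u|^2$, where $\|k_L\|_{L^r}\lesssim L^{3-5/r}$ for $1\le r<\frac53$. By Young's inequality, for $q_1,q_2\in\{q,\infty\}$,
\begin{multline*}
\|(k_L*(g_1g_2))g_3\|_{L^2}+\|(k_L*(g_1g_3))g_2\|_{L^2}\\
\lesssim L^{-2+5/q_1+5/q_2}\|g_1\|_{L^{q_1}}\|g_2\|_{L^{q_2}}\|g_3\|_{L^2}.
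\end{multline*}
Write each of the three factors $u$ in $\Phi_{hi}u$ as $P_{\le\Lambda/20}u+P_{>\Lambda/20}u$. The term with three low frequency factors is annihilated by $1_{|D|\ge\Lambda/2}$. In every other term we put a high frequency factor in $L^2$, and in the two remaining factors we write $u=\chi_1u+(1-\chi_1)u$. This gives
\begin{equation}\label{tame}
\|1_{|D|\ge\Lambda/2}(\Phi_{hi}u)\|_{L^2}\lesssim Y^2a(\Lambda/20),\quad Y=\frac{\|\chi_1u\|_{L^q}}{L^{1/20}}+\frac{\|(1-\chi_1)u\|_{L^\infty}}L .
\end{equation}
Similarly $\|\Phi_{hi}\|_{L^\infty}\lesssim Y^2$. By \eqref{B2} and \eqref{Linf},
$$\int_0^tY^2\lesssim L^{-1/10}+L^{-2}\Lambda^{17/9}\lesssim\Lambda^{-1/20}.$$

\emph{Step 3. Iteration.} Duhamel's formula, \eqref{data} and the two steps above give
$$a(\Lambda)\lesssim\Lambda^{-1}+\Lambda^{-1/20}a(\Lambda/20).$$
Starting from $a\le1$ and iterating twenty times, we obtain \eqref{hf1} with $K_1=20^{20}K_0$.

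\emph{Step 4. Proof of \eqref{hf2}.} Fix a dyadic interval. Let $u_\Lambda$ be the Littlewood--Paley piece of $u$ with frequencies in $[\Lambda/2,2\Lambda]$, where $\Lambda\ge20K_1h^{-3}$ on this interval. The product $\Phi_{lo}P_{\le\Lambda/20}u$ has frequencies below $\Lambda/2$. So, by \eqref{pot}, \eqref{tame} and \eqref{hf1},
$$\|(i\partial_t+\tfrac12\Delta)u_\Lambda\|_{L^1L^2}\lesssim\left(\|\Phi\|_{L^1L^\infty}+1\right)\Lambda^{-1}\lesssim h^{-1}\Lambda^{-1}.$$
By \eqref{stri}, the norm of $u_\Lambda$ in \eqref{hf2} is $O(h^{-1}\Lambda^{s-1})$ on this interval. The sum over $\Lambda$ is $O(h^{2-3s})=O(h^{7/20})$, and we then sum over the intervals.
\end{proof}

\section{Localization in phase space}\label{micro}

\subsection{The classical dynamics}
We measure position in units of $R$, velocity in units of $h^{-3}$, and use the time $d\tau=h^{-5}dt$. A particle in the field of an infinitely thin shell then obeys
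\begin{equation}\label{incl}
(\dot y,\dot\xi)\in\mathcal X(y,\xi)=\left\{\left(\xi+\tfrac25y,\ -\tfrac35\xi-F\right):F\in\mathcal F(y)\right\},
\end{equation}
where $\mathcal F(y)=\{0\}$ for $y<1$, $\mathcal F(y)=\{\frac{12}{25}y^{-4}\}$ for $y>1$, and $\mathcal F(1)=[-C_0,C_0]$. Here $C_0\ge1$ is the absolute constant from the proof of Lemma \ref{prop} below; its value plays no role.

Let $w=\xi+\frac25y$ be the velocity relative to the frame, and let $H=\frac12w^2+\mathcal V(y)$, where
$$\mathcal V(y)=0.12(1-y^2)\ \ (y\le1),\qquad\mathcal V(y)=0.28-0.16y^{-3}-0.12y^2\ \ (y\ge1).$$
For $y\ne1$ we have $\dot w=-\frac15w-\mathcal V'(y)$, and $w=0$ almost everywhere on the set of times $\{y=1\}$. Hence, along every trajectory,
\begin{equation}\label{Hdot}
\dot H=-\tfrac15w^2\quad\text{a.e.}
\end{equation}
The equilibria with $y>0$ are the shell $z_*=(1,-\frac25)$, where $\mathcal V=0$, and the point $y=y_*$, $w=0$. At $y_*$ the function $\mathcal V$ attains its maximum over $[1,\infty)$,
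$$E_*=0.28-0.2\cdot2^{2/5}=0.01609\ldots,\qquad\text{so that}\quad2E_*<0.18^2 .$$
Define the closed sets
\begin{gather*}
\A=\{0<y\le y_*,\ H\le E_*\}\cup\{y\ge y_*,\ -\tfrac25y_*\le\xi\le0\},\\
\A^{(3)}=\{(y,\xi_1-\xi_2+\xi_3):(y,\xi_k)\in\A,\ k=1,2,3\}.
\end{gather*}
On $\A^{(3)}$ we have
\begin{equation}\label{A3}
y>0.93,\qquad|w|<0.54\ \text{ if }y<y_*,\qquad\xi>-0.92\ \text{ if }y\ge y_* .
\end{equation}

\begin{lemma}\label{class}
Consider a trajectory of \eqref{incl}, followed backward from $\tau=0$.
\begin{enumerate}
\item If it exists for all $\tau\le0$, with $y\ge c_1$ and $\xi$ bounded, then it starts in $\A$.
\item If it starts at a point with $0<y<0.9$, $w<0$ and $y+\xi\le4c_0$, then it never meets $\A^{(3)}$, and $\xi\to-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\dot y=\xi+\frac25y$, the function $y$ is bounded for $\tau\le0$. By \eqref{Hdot}, $w\in L^2$. As $w$ is Lipschitz, $w\to0$ when $\tau\to-\infty$. All limit points are therefore equilibria, and $H\le E_*$ for all $\tau\le0$. This proves the claim if $y(0)\le y_*$.

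Let $y(0)>y_*$. The trajectory cannot reach $y=y_*$, since it would then be the equilibrium. Thus $0\le F\le\frac{12}{25}y_*^{-4}=\frac6{25}y_*$ along it, and
$$\xi(0)=-\int_{-\infty}^0e^{3\tau/5}F\,d\tau\in[-\tfrac25y_*,0].$$

(2) While $y<1$, we have $\frac d{d\tau}(y+\xi)=\frac25(y+\xi)$. So, going backward, $y+\xi\le4c_0=0.016$ and $w\le0.016-0.6y$. Also $w$ remains negative, as $\dot w>0$ when $w=0$. Hence $y$ increases to $1$, with $w\le-0.542$ for $y\ge0.93$, and $w\le-0.584$ at $y=1$.

By \eqref{Hdot}, on $1\le y\le y_*$ we have $w^2\ge0.584^2-2E_*>0.55^2$. The trajectory thus reaches $y_*$ with $w<-0.55$ and $\xi<-1$. From then on $y\ge y_*$ and $F<0.28$, so $\xi$ decreases to $-\infty$. Comparing with \eqref{A3} completes the proof.
\end{proof}

\subsection{Propagation of singularities}
Let $f_t$ be the function \eqref{f} with $t_1=t$, $h=h(t)$ and $\sigma=0$, extended by zero to $y\le0$. We use the standard semiclassical calculus \cite{Z}, with $\mathrm{Op}_h(a)=a^w(y,hD)$.

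\begin{definition}
Let $\alpha>0$. A point $z\in(0,\infty)\times\R$ lies outside of $\Sigma_\alpha$ if there are $a\in C_c^\infty$ with $a(z)\ne0$ and $C>0$ such that
$$\|\mathrm{Op}_{h(t)}(a)f_t\|_{L^2}\le Ch(t)^\alpha$$
for all sufficiently small $h_0$, all admissible data, and all $t\le t^*$, whenever \eqref{B1} and \eqref{B2} hold on $[0,t^*]$.
\end{definition}

The set $\Sigma_\alpha$ is closed in $(0,\infty)\times\R$. By ellipticity and a partition of unity, the same bound holds for any bounded family of symbols supported in a compact set disjoint from $\Sigma_\alpha$.

A function on $\R^5$ with frequencies at most $\Lambda$ restricts on a line to a function with frequencies at most $\Lambda$. So \eqref{hf1} gives, with $K=4K_1$,
\begin{equation}\label{hf3}
\|1_{|hD|\ge K}(\theta f_t)\|_{L^2}\lesssim_\theta h^3\quad\text{for }\theta\in C_c^\infty(0,\infty).
\end{equation}
By \eqref{B2} and Hardy's inequality, $\|\chi_1u\|_{L^2}\lesssim R^s\le h$. Consequently,
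\begin{equation}\label{apriori}
\Sigma_\alpha\subset\{|\xi|\le K\}\ \text{ for }\alpha\le3,\qquad\Sigma_\alpha\subset\{y\ge c_1\}\ \text{ for }\alpha\le1 .
\end{equation}

\begin{lemma}[Local propagation]\label{prop}
Let $z_0=(y_0,\xi_0)\in\Sigma_\alpha$, $z_0\ne z_*$. Assume that either
\begin{enumerate}
\item[(a)] $\alpha<1$, or
\item[(b)] $\alpha<\frac53$, $z_0\notin\A^{(3)}$, and $\Sigma_{\alpha'}\subset\A$ for all $\alpha'<1$.
\end{enumerate}
Then for every small $\delta>0$ the set $\Sigma_\alpha$ contains a point within distance $C(z_0)\delta^2$ of $z_0-\delta\mathcal X(z_0)$.
\end{lemma}

\begin{proof}
Suppose that this fails for some small $\delta$. We will show that $z_0\notin\Sigma_\alpha$. Fix $t_1\le t^*$ and $h=h(t_1)$. Consider $f$ from \eqref{f} on $-\delta\le\sigma\le0$, or back to $t=0$ if that comes first. Let $\epsilon>0$ be small, depending on $\alpha$.

\emph{Step 1. A test solution.} Choose cutoffs $\theta_1,\theta,\theta_2$ in $y$, each equal to $1$ near the support of the previous one. They equal $1$ for $|y-y_0|\le(|\xi_0|+1)\delta$ and vanish for $|y-y_0|\ge(|\xi_0|+2)\delta$. Let $\bar F$ be the element of $\mathcal F(y_0)$ if $y_0\neq1$, and $\bar F=0$ if $y_0=1$. Define a bounded function $W(\sigma,y)$ by
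$$\partial_yW=\theta\,(\partial_yU-\bar F),\qquad\bar Fy+W=U\ \text{ on }\operatorname{supp}\theta_1 .$$
By \eqref{feq} and Proposition \ref{motion}, $|\partial_yW|\le C(z_0)\delta$ if $y_0\ne1$, and $|\partial_yW|\le1$ if $y_0=1$. Split $W=W_{lo}+W_{hi}$, with $W_{lo}=P_{\le h^{-1+\epsilon}}W$.

Let $a$ be a real symbol supported in the ball of radius $\delta^2$ about $z_0$, with $a(z_0)\ne0$, and let $\|g_0\|_{L^2}=1$. Let $g$ solve
$$ih\partial_\sigma g=\tfrac12(hD)^2g+(\bar Fy+W_{lo})g,\qquad g(0)=\mathrm{Op}_h(a)g_0 .$$
Then $\|g\|_{L^2}+\|hDg\|_{L^2}\lesssim1$. Remove the term $\bar Fy$ by passing to a uniformly accelerated frame. Apply both cases of Lemma \ref{speed}, with $e=\pm1$, time $h\sigma$ and potential $h^{-2}W_{lo}$. It follows that $g(\sigma)$ is microlocalized, up to $O(h^\infty)$ in $L^2$, in the set
\begin{equation}\label{tube}
|y-y_0-\sigma\xi_0|\le C(z_0)\delta^2,\qquad|\xi-\xi_0+\sigma\bar F|\le
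\begin{cases}C(z_0)\delta^2,&y_0\ne1,\\ C_0\delta,&y_0=1,\end{cases}
\end{equation}
with an absolute constant $C_0$.

\emph{Step 2. Duality.} Since $g$ is negligible on the support of $\theta_1'$,
\begin{equation}\label{dual}
\frac d{d\sigma}\langle\theta_1f,g\rangle=\frac1{ih}\int W_{hi}\,\theta_1f\bar g\,dy+O(h^\infty).
\end{equation}
By Proposition \ref{motion}, the point $(y,\xi)$ at $\sigma=-\delta$ corresponds to the point $((1+\delta)^{-2/5}y,(1+\delta)^{3/5}\xi)+o(1)$ in the variables of $f_t$ at that time. The set \eqref{tube} is thereby mapped to within $O(\delta^2)$ of $z_0-\delta\mathcal X(z_0)$. So, by our supposition, $|\langle\theta_1f,g\rangle|\lesssim h^\alpha$ at $\sigma=-\delta$. If the interval ends at $t=0$ instead, the same bound holds there, because the data are microlocalized at $z_*\ne z_0$ up to $O(h_0^{10})$. It remains to prove that
$$\mathcal K=h^{-1}\iint W_{hi}\,\theta_1f\bar g\,dy\,d\sigma=O(h^\alpha).$$

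\emph{Step 3. Case (a).} We have $W_{hi}=\mathcal M\partial_y^2W$, where $\mathcal M=-D^{-2}P_{>h^{-1+\epsilon}}$. By \eqref{feq},
$$\partial_y^2W=\psi|f|^2+\psi_1m+\psi_2 ,$$
where $\psi,\psi_1,\psi_2$ are smooth, supported in $\operatorname{supp}\theta$, and bounded with all derivatives uniformly in $h$. Introduce the seminorm
$$[B]=\inf\left\{\|hDB'\|_{L^2L^2}+\|B''\|_{L^2L^2}:B=B'+B''\right\}.$$
By Plancherel's theorem,
\begin{equation}\label{M}
h^{-1}\Big|\iint(\mathcal MB_1)B_2\Big|\lesssim h^{1-4\epsilon}[B_1][B_2].
\end{equation}
Lemma \ref{bil} applies to $g$ and to the localized pieces of $f$. It gives
\begin{equation}\label{br}
[\psi|f|^2]+[\theta_1f\bar g]\lesssim1,\qquad\|\theta_2f\|_{L^2L^\infty}+\|g\|_{L^2L^\infty}\lesssim h^{-1/3}.
\end{equation}
Since $\partial_ym=|f|^2$, we also have $[\psi_1m+\psi_2]\lesssim h^{2/3}$. Therefore $|\mathcal K|\lesssim h^{1-4\epsilon}$, which settles case (a). Moreover, $\psi_1m+\psi_2$ contributes only $O(h^{5/3-4\epsilon})$.

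\emph{Step 4. Case (b).} The fiber of $\A$ over $y_0$ is a compact interval or empty. Choose $b\in C_c^\infty(\R)$ equal to $1$ near this fiber, such that
\begin{equation}\label{nonres}
\xi_0\notin\operatorname{supp}b-\operatorname{supp}b+\operatorname{supp}b .
\end{equation}
This is possible since $z_0\notin\A^{(3)}$, and the choice is made before that of $\delta$. Put $f_A=b(hD)\theta_2f$ and $f_B=\theta_2f-f_A$. As $\A$ is closed and $\delta$ is small, hypothesis (b) and \eqref{hf3} give $\|f_B\|_{L^\infty L^2}\lesssim h^{1-\epsilon}$. Also $\|f_A\|_{L^2L^\infty}\lesssim h^{-1/3}$. Using \eqref{br} and $L^2L^2$ norms, we get
$$[\psi(|f|^2-|f_A|^2)]+[\theta_1f_B\bar g]\lesssim h^{2/3-\epsilon},\qquad\text{and hence}\qquad[\psi|f_A|^2]\lesssim1 .$$
Now replace $|f|^2$ by $|f_A|^2$ in $\mathcal K$, and then the remaining $f$ by $f_A$. By \eqref{M},
$$\mathcal K=h^{-1}\iint\mathcal M(\psi|f_A|^2)\,\theta_1f_A\,\bar g+O(h^{5/3-5\epsilon}).$$
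Up to $O(h^\infty)$, the function $\mathcal M(\psi|f_A|^2)\theta_1f_A$ has semiclassical frequencies in any fixed neighborhood of the set in \eqref{nonres}. Those of $g$ are within $O(\delta)$ of $\xi_0$. So the last integral is $O(h^\infty)$.

In both cases \eqref{dual} yields $\|\mathrm{Op}_h(a)f_{t_1}\|_{L^2}\lesssim h^\alpha$, a contradiction.
\end{proof}

\begin{proposition}[Localization]\label{loc}
\begin{enumerate}
\item For $\alpha<1$ we have $\Sigma_\alpha\subset\A$.
\item For $\alpha<\frac53$, the set $\Sigma_\alpha$ does not meet
$$\{\tfrac12-c_0\le y\le\tfrac12+2c_0,\ \ \xi\le-\tfrac12+2c_0\}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
We use Haddad's viability theorem (\cite{Had}, \cite[Chapter 4]{AC}). It concerns an upper semicontinuous map $\mathcal Y$ with nonempty compact convex values, and a locally closed set $S\subset\R^n$. If at every $z\in S$ some $v\in\mathcal Y(z)$ satisfies $\liminf_{\delta\downarrow0}\delta^{-1}\operatorname{dist}(z+\delta v,S)=0$, then from every point of $S$ there starts a solution of $\dot z\in\mathcal Y(z)$ that stays in $S$ for a positive time. We take $\mathcal Y=-\mathcal X$.

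(1) By Lemma \ref{prop}(a), and since $0\in\mathcal X(z_*)$, the theorem applies to $S=\Sigma_\alpha$. By \eqref{apriori}, this set is closed in $\R^2$. So each of its points has a backward trajectory that stays in it for all $\tau\le0$. Now use \eqref{apriori} and Lemma \ref{class}(1).

(2) By part (1) and Lemma \ref{prop}(b), the theorem applies to $S=\Sigma_\alpha\setminus\A^{(3)}$. Suppose that a point of the given set is in $\Sigma_\alpha$. By Lemma \ref{class}(2), its backward trajectory never meets $\A^{(3)}$, so it stays in $\Sigma_\alpha$, and $\xi\to-\infty$ along it. This contradicts \eqref{apriori}.
\end{proof}

\section{The interior of the shell}\label{inner}

\begin{proposition}\label{int-prop}
We have $\|\chi_1u\|_{L^\infty([0,t^*];\dot H^s)}+\|\chi_1u\|_{L^2([0,t^*];L^q)}\lesssim h_0^{1/100}$.
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth function of $y=|x|/R(t)$, equal to $1$ for $y\le\frac12$ and to $0$ for $y\ge\frac12+c_0$. Let $P=P(t)$ be as in Proposition \ref{hf}. Its kernel lives at the scale $h^3\ll R$, so $\chi_1P(1-\chi)$ is a smoothing operator of size $O(h^\infty)$. By \eqref{hf2} and \eqref{mult}, it suffices to estimate $\chi_1P(\chi u)$.

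\emph{Step 1. The equation.} Let $\Phi^\flat$ be the potential generated by $1_{y\le0.6}|u|^2$. By Newton's theorem, $\Phi=\Phi^\flat+\beta(t)$ on the support of $\chi$, for a real function $\beta$ of time only. We remove $\beta$ by multiplying $u$ with $\exp(i\int_0^t\beta)$. Then $v=P(\chi u)$ solves
\begin{equation}\label{v}
(i\partial_t+\tfrac12\Delta)v=P(\Phi^\flat\chi u)+i\dot P(\chi u)+P\,\mathcal Cu,
\end{equation}
where $\mathcal C=i\partial_t\chi+\nabla\chi\cdot\nabla+\frac12\Delta\chi$. Since $\chi u_\star=0$, we have $\|v(0)\|_{\dot H^s}\lesssim h_0^{10}$.

\emph{Step 2. The first two terms.} By \eqref{B2}, \eqref{hf3} and Proposition \ref{loc}(1),
$$\|1_{y\le0.6}\,u\|_{L^2}\lesssim h^{0.95}.$$
As in \eqref{pot}, $\|\Phi^\flat\|_{L^\infty}\lesssim h^{1/5}\|\chi_1u\|_{L^q}^2+h^{-4.1}$. On the support of $1-\chi_1$ we have the better bound $|\Phi^\flat|\lesssim h^{-4.1}$. Also $|x||\nabla\Phi^\flat|\le3|\Phi^\flat|$. Write $\chi=\chi_1+(\chi-\chi_1)$. Using \eqref{mult} and \eqref{B2} for the first part, and Bernstein's inequality for the second,
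$$\|P(\Phi^\flat\chi u)\|_{\dot H^s}\lesssim h^{1/5}\|\chi_1u\|_{L^q}^2+h^{-4.1}+h^{-3s-4.1+0.95}.$$
The symbol of $\dot P$ is $O(h^{-5})$ and is supported at frequencies comparable to $100K_1h^{-3}$. So \eqref{hf1} gives $\|\dot P(\chi u)\|_{\dot H^s}\lesssim h^{-5+3-3s}$. Since $3s=1.65$, both terms are $O(h_0^{1/5})$ in $L^1\dot H^s$, by \eqref{int} and \eqref{B2}.

\emph{Step 3. Waves that can reach the origin.} Let $\theta(y)$ be equal to $1$ near $[\frac12,\frac12+c_0]$ and supported in $(\frac12-c_0,\frac12+2c_0)$. Let $b(\xi)$ be equal to $1$ on $[-\frac12+2c_0,2K]$ and supported in $[-\frac12+c_0,3K]$. Decompose
$$\theta f_t=(1-b(hD))\theta f_t+b(hD)\theta f_t .$$
By \eqref{f}, this induces a decomposition $u=u_1+u_2$ on the support of $\mathcal C$. By Proposition \ref{loc}(2) and \eqref{hf3}, $\|u_1\|_{L^2}\lesssim h^{1.66}$ there. The operator $P\mathcal C$ maps $L^2$ to $\dot H^s$ with norm $O(h^{-5-3s})$. Hence $\|P\mathcal Cu_1\|_{L^1\dot H^s}\lesssim h_0^{1/100}$.

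By \eqref{stri}, the part of $v$ generated by $v(0)$ and by all sources other than $P\mathcal Cu_2$ is $O(h_0^{1/100})$ in $L^\infty\dot H^s\cap L^2L^q$.

\emph{Step 4. Waves that cannot.} The remaining part of $v$ is
$$v_2(t)=-i\int_0^tP(t')e^{i(t-t')\Delta/2}\,\mathcal Cu_2(t')\,dt'.$$
Fix $t'<t$, and let $R'=R(t')$, $h'=h(t')$, $d=t-t'$. By Proposition \ref{motion}, $d\le(1+o(1))h'^5$.

The function $\mathcal Cu_2(t')$ is a superposition, with total weight $O(h'^{-C})$, of spherical waves $\psi(|x'|/R')e^{ik|x'|}$. Here $\psi$ ranges over a bounded set of smooth functions supported in $[\frac12,\frac12+c_0]$, and $h'^3k\in\operatorname{supp}b$. The free evolution of such a wave is an integral with the phase $\frac{|x-x'|^2}{2d}+k|x'|$. For $|x|\le4c_1R'$, the gradient of this phase in $x'$ has length at least
$$\frac{|x'|+kd-|x|}d\ge\frac{R'}d\Big(\tfrac12-(\tfrac12-c_0)(1+o(1))-4c_1\Big)\ge\frac{c_0R'}{2d}.$$
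Each integration by parts thus gains a factor $d/R'^2\lesssim h'$. So $e^{id\Delta/2}\mathcal Cu_2(t')$ is $O(h'^\infty)$ on $|x|\le4c_1R'$.

The support of $\chi_1(t)$ lies in $|x|\le2c_1R'$, and $P(t')$ has a rapidly decaying kernel at the scale $h'^3$. Integrating in $t'$, we obtain $|v_2|+|\nabla v_2|\lesssim h_0$ on this support. Hence $\chi_1v_2$ is $O(h_0)$ in $L^\infty\dot H^s\cap L^2L^q$, which finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{end}

Take $h_0$ small, and let $u_0$ be admissible. Propositions \ref{motion} and \ref{int-prop} give \eqref{B1} and \eqref{B2} with strict inequalities. By continuity, these bounds hold on the whole maximal interval of existence $[0,T)$, and so does Proposition \ref{motion}.

Since $h^5>0$ decreases at the rate $1+o(1)$, the time $T$ is finite. Then $\|\nabla u(t)\|_{L^2}\to\infty$, which forces $h(t)\to0$ as $t\to T$. Integrating from $t$ to $T$, we find
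$$R(t)=(1+o(1))(T-t)^{2/5},\qquad\|\nabla u(t)\|_{L^2}=\left(\tfrac25+o(1)\right)(T-t)^{-3/5},$$
uniformly on $[0,T)$. Together with the first claim of Proposition \ref{motion}, this proves parts (1) and (2) in the normalization \eqref{eq}, once $h_0$ is small depending on $\varepsilon$.

For part (3), let $\zeta(x)$ be smooth, equal to $0$ near the origin and to $1$ near infinity. Since $|\Phi|\lesssim|x|^{-3}$,
$$\frac d{dt}\|\zeta(u(t+\delta)-u(t))\|_{L^2}^2\lesssim_\zeta1+\|\nabla u(t)\|_{L^2}+\|\nabla u(t+\delta)\|_{L^2}.$$
By part (1), $\|\nabla u\|_{L^2}$ is integrable on $[0,T)$. Integrating from a fixed time close to $T$, and using the continuity of $u$ at that time, we see that $\zeta u(t)$ is Cauchy in $L^2$ as $t\to T$. Thus $u(t)\to u^*$ in $L^2(|x|>r)$ for every $r>0$, and $\|u^*\|_{L^2}^2\le\varepsilon$ by part (2). The conservation of mass gives part (3).

Finally, let $\mathcal O$ consist of the nonzero radial $H^1$ functions whose rescaling to unit mass is admissible. This rescaling is continuous on $H^1\setminus\{0\}$, so $\mathcal O$ is open. Undoing the normalization of Section \ref{pre} yields the constants in the statement. \qed

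\end{document}
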